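\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\V}{\mathbb V}
\newcommand{\ii}{\mathbf i}
\newcommand{\Y}{\mathcal Y}
\newcommand{\FM}{\mathcal{FM}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\iso}{\overset{\sim}{\longrightarrow}}
\numberwithin{equation}{section}

\begin{document}

\title{Factorizable $\mathcal D$-modules at rational level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{}
Let $\g$ be a simple complex Lie algebra, let $\kappa\in\C^*$, and put $q=\exp(\pi\ii/\kappa)$. Khoroshkin and Schechtman \cite{KS} attach to these data a braided tensor category $\FM_\kappa$ of factorizable $\mathcal D$-modules. For $\kappa\notin\Q$, their main theorem is a tensor equivalence

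(a) $\FM_\kappa\iso\Mod(\g)_\kappa$

\noindent with Drinfeld's category. At rational $\kappa$ the Drinfeld associator has poles, and they ask which category should then stand on the right.

In this paper we extend (a) to rational $\kappa$. Let $\KL_\kappa$ be the Kazhdan--Lusztig category of modules over the affine Lie algebra $\hat\g$ at shifted level $\kappa\notin\Q_{\ge0}$. We define a commutative algebra $\A_\kappa$ in its ind-completion. Theorem \ref{fm} gives a braided tensor equivalence

(b) $\FM_\kappa\iso\Mod(\A_\kappa)$

\noindent with the category of finitely generated $\A_\kappa$-modules. For irrational $\kappa$ the algebra is the unit object, and (b) is (a). Positive rational levels reduce to negative ones. The only hypothesis is condition \eqref{ell}, which excludes some roots of unity $q$ of very small order.

The substance of the proof is Theorem \ref{main}, which needs no such hypothesis. \emph{For every simple $\g$ and every $\kappa\notin\Q_{\ge0}$}, an explicit functor of coinvariants is a braided tensor equivalence

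(c) $W:\KL_\kappa\iso\Rep_q$

\noindent with the category of finite dimensional modules over Lusztig's quantum group. The square of \cite{KS} thus becomes
$$\begin{array}{ccc}
\mathcal{FS}_q&\simeq&\FM_\kappa\\
\downarrow&&\downarrow\\
\mathcal C_q&\simeq&\Mod(\A_\kappa)
\end{array}$$
where $\mathcal{FS}_q$ consists of factorizable sheaves and $\mathcal C_q$ of graded modules over the small quantum group.

For simply laced $\g$, an equivalence (c) was constructed by Kazhdan and Lusztig \cite{KL}, apart from some rational levels with small numerator. The work of Etingof and Penneys \cite{EP} reduces the list of exceptions, cf.\ \cite{LW}. Lusztig \cite{Lu2} stated the extension to the other types for numerators above an unspecified constant. Chen and Fu \cite{CF} proved an Iwahori version under restrictions on the level, and McRae \cite{M} recently proved the rigidity of $\KL_\kappa$. In \cite{LW}, (c) is still a hypothesis in types $B,C,F,G$. A proof at the levels dual to admissible ones is announced there, and forthcoming work on all types is mentioned. We know of no earlier proof covering all types and levels. Ours is uniform and does not assume rigidity.

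The functor $W$ adds an irregular singularity at infinity to the KZ equations, turning them into the dynamical equations of \cite{FMTV}. Their normalized solutions at infinity exist for every $\kappa$. The idea of using these solutions to kill the associator is due to Toledano Laredo \cite{TL}, who worked with a formal parameter. We use his results and those of \cite{TX} as an input. At a root of unity we obtain the divided powers from Stokes matrices against generic Verma modules. This step is suggested by Gaitsgory's mixed quantum group \cite{G}; see also \cite{BBMY} for a related microlocal fiber functor. The passage from (c) to (b) combines \cite{BFS} with the de-equivariantization of \cite{AG}.

\subsection{Open questions}
We do not describe $\FM_\kappa$ when \eqref{ell} fails. That condition is inherited from \cite{BFS} and is used only in \ref{alg}--\ref{fm}. The equivalence (c) cannot extend to all positive rational $\kappa$, since at a non-negative integral level the unit of $\KL_\kappa$ is not simple. It would be interesting to construct (b) directly, without passing through $\mathcal C_q$.

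\subsection{Notation}\label{not}
We write $X\supset Y$ for the weight and root lattices, $X^+$ for the dominant weights and $Y^+$ for the cone spanned by the simple roots $\alpha_i$. The invariant form is normalized by $\alpha\cdot\alpha=2$ for short roots. Put $d_i=\alpha_i\cdot\alpha_i/2$ and $c(\lambda)=\lambda\cdot(\lambda+2\rho)/2$. The Chevalley generators are $e_i,f_i$, and $V_\lambda$ is the simple $\g$-module with highest weight $\lambda$. For an orthonormal basis $x^a$ put $\Omega=\sum x^a\otimes x^a$, and let $\Omega^0$ be its Cartan part. We set $h=1/\kappa$, $q^x=e^{\pi\ii hx}$ and $q_i=q^{d_i}$.

An object of $\Rep_q$ is a finite dimensional $X$-graded space with an action of the divided powers $E_i^{(n)},F_i^{(n)}$, as in \cite{Lu}. The coproduct is $E_i\mapsto E_i\otimes K_i+1\otimes E_i$, $F_i\mapsto F_i\otimes1+K_i^{-1}\otimes F_i$. The braiding is $Pq^{\Omega^0}\sum_{\nu\in Y^+}\Theta_\nu$, where $P$ is the flip, $\Theta_\nu\in U^+_\nu\otimes U^-_{-\nu}$, and
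\begin{equation}\label{rank1}
\Theta_{n\alpha_i}=q_i^{n(n-1)/2}\,(q_i-q_i^{-1})^n\,\frac{E_i^n\otimes F_i^n}{[n]_{q_i}!}.
\end{equation}
The Weyl modules are denoted by $\Delta(\lambda)$. Until \ref{alg} we assume $\kappa\notin\Q_{\ge0}$.

\section{Definition of the functor $W$}

This section introduces $W$ and the solutions of the KZ equations through which we study it.

\subsection{}
Write $x_n=x\otimes t^n$. The level of $\hat\g$ is fixed so that the Sugawara operators are $L_n=\frac h2\sum_{a,j}{:}x^a_jx^a_{n-j}{:}$. A \emph{nil-module} is a finite dimensional graded $\g[t]$-module. A $\g$-module is regarded as a $\g[t]$-module by evaluation at $0$.

The category $\KL_\kappa$ consists of the quotients of the induced $\hat\g$-modules $\Ind A$, where $A$ is a nil-module. It is abelian and has a contragredient duality $D$, and every object is the cokernel of a map between induced modules. The vacuum module $\V=\Ind\C$ is simple, so $D\V=\V$. If $\kappa\notin\Q$, the category is semisimple and every object is induced from a $\g$-module. These facts hold in all types, see \cite{KL,Z,M}.

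\subsection{}
Fix a real strictly dominant element $\mu$ of the Cartan subalgebra, with $\mu\cdot\beta\ne0$ for all nonzero $\beta\in X$. Let $\mathfrak m=t^{-1}\g[t^{-1}]$. Define its character $\chi$ by $\chi(x_{-1})=\kappa\,\mu\cdot x$ and $\chi(x_{-n})=0$ for $n>1$. Put
$$W(M)=M\big/\textstyle\sum_{y\in\mathfrak m}(y-\chi(y))M,$$
and write $[m]$ for the class of $m$. The functor $W$ is right exact and $X$-graded, and $W(\Ind A)=A$. The Sugawara formula gives $[L_{-1}m]=\mu[m]$.

\subsection{Blocks}\label{blocks}
For distinct points $z_1,\dots,z_n\in\C$, let $\Gamma_z$ be the Lie algebra of $\g$-valued rational functions which are regular outside the $z_k$ and vanish at $\infty$. It acts on $M_1\otimes\dots\otimes M_n$ by Laurent expansion at the $z_k$. Expansion at $\infty$ makes $\chi$ a character of $\Gamma_z$. A \emph{block} is a multivalued holomorphic family of linear maps $\psi(z)$ from $\bigotimes M_k$ to a fixed vector space, such that
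$$\psi\gamma=\chi(\gamma)\psi\quad(\gamma\in\Gamma_z),\qquad \partial_k\psi=\psi L_{-1}^{(k)}.$$

If $M_k=\Ind A_k$, then $\bigotimes M_k$ is freely generated over $U(\Gamma_z)$ by $\bigotimes A_k$. Write $z_{kl}=z_k-z_l$. The usual derivation of the KZ equations identifies blocks with solutions of the integrable system $d\psi=\psi\omega$ on $\bigotimes A_k$, where
\begin{equation}\label{kz}
\omega=\sum_k\mu^{(k)}dz_k+h\sum_{k<l}\sum_{r,s\ge0}(-1)^r\binom{r+s}{r}\sum_a(x^a_r)^{(k)}(x^a_s)^{(l)}\frac{dz_{kl}}{z_{kl}^{r+s+1}} .
\end{equation}
Conjugation by powers of the $z_{kl}$, prescribed by the gradings, makes the poles logarithmic along the divisors where points collide. Formal solutions along these divisors therefore converge.

We also allow one of the $A_k$ to be a highest or lowest weight Verma module over $\g$. In all cases \eqref{kz} is a direct sum of finite dimensional systems, indexed by the total weight.

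\subsection{Canonical solutions}\label{ode}
We recall a classical fact \cite{BJL,Wa}. Consider a system $\psi'=\psi\,(T_0+B/z+O(z^{-2}))$, holomorphic near $\infty$, with $T_0$ real diagonal. Assume that the block diagonal part $B^0$ of $B$ is scalar on each eigenspace of $T_0$. Put $N=z^{B^0}e^{zT_0}$ and $S_\pm=\{|\arg z\mp\pi/2|\le\pi/4\}$. Then there are unique fundamental solutions
$$\Psi_\pm=N\,(1+O(z^{-1})),\qquad z\to\infty\text{ in }S_\pm .$$
The estimate persists in closed subsectors of $|\arg z\mp\pi/2|<\pi$. If $T_0$ is fixed and the other coefficients depend holomorphically on parameters, then so do the $\Psi_\pm$, with locally uniform estimates.

We shall often use the following remark.

(U) \emph{If $T$ is a constant operator and $N^{-1}TN$ has a limit in $S_+$ or in $S_-$, then $T$ equals this limit.}

\noindent Indeed, a nonzero entry of $T$ between different eigenvalues of $T_0$ would grow exponentially on a boundary ray of the sector. The other entries commute with $N$.

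\subsection{Two points}\label{two}
Apply \ref{ode} to \eqref{kz} with $(z_1,z_2)=(z,0)$, so that $N=z^{h\Omega^0}e^{z\mu^{(1)}}$. We get blocks $\Psi_\pm(z)$ with values in $A_1\otimes A_2$. For general $z_2$ put $\Psi_\pm(z_1,z_2)=e^{z_2(\mu^{(1)}+\mu^{(2)})}\Psi_\pm(z_{12})$.

Continuing across the positive real axis, define the \emph{Stokes matrix}
$$\Theta_{A_1,A_2}=\Psi_-\Psi_+^{-1}.$$
It is constant in $z$ and entire in $h$. Since $N^{-1}\Theta N\to1$ as $z\to+\infty$, the operator $\Theta-1$ strictly raises the eigenvalue of $\mu^{(1)}$. Similarly, the Stokes matrix across the negative axis is $1$ plus an operator which strictly lowers it.

The reduction of $m_1\otimes m_2$ to $A_1\otimes A_2$ is a polynomial in $z^{-1}$ with constant term $[m_1]\otimes[m_2]$. Hence
\begin{equation}\label{asy}
N^{-1}\Psi_\pm(z)(m_1\otimes m_2)\longrightarrow[m_1]\otimes[m_2]\quad\text{in }S_\pm.
\end{equation}
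By (U), every $\hat\g$-morphism $f$ of induced modules satisfies $\Psi_\pm\circ(f\otimes1)=(Wf\otimes1)\Psi_\pm$, and likewise in the second factor. Passing to cokernels, we obtain blocks
$$\Psi_\pm:M_1\otimes M_2\to WM_1\otimes WM_2$$
and operators $\Theta_{M_1,M_2}$ for all objects of $\KL_\kappa$. They are natural, and they satisfy \eqref{asy} and $\Psi_-=\Theta\Psi_+$.

\subsection{Three points}\label{three}
Take three induced modules. Let $Z_\pm$ be the canonical solution of the $z_3$-equation for $z_{23}\to\infty$ in $S_\pm$, with normalizing factor
$$N_3=z_{23}^{h(\Omega^0_{13}+\Omega^0_{23})}e^{z_3\mu^{(3)}}.$$
For $k=1,2$, the operator $(Z_\pm\omega_k-\partial_kZ_\pm)Z_\pm^{-1}$ does not depend on $z_3$, by integrability. By (U), it is the coefficient of $dz_k$ in the two point system. Therefore
$$\Psi^{(12)3}_\pm=(\Psi_+(z_1,z_2)\otimes1)\,Z_\pm$$
is a fundamental solution of \eqref{kz}. In the same way, letting $z_{13}\to\infty$ in $S_\pm$ with the factor $z_{13}^{h(\Omega^0_{12}+\Omega^0_{13})}e^{z_1\mu^{(1)}}$ and using $1\otimes\Psi_+(z_2,z_3)$, we define $\Psi^{1(23)}_\pm$.

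\subsection{Lemma}\label{same}
\emph{In the domain $\operatorname{Im}z_1>\operatorname{Im}z_2>\operatorname{Im}z_3$ one has $\Psi_+^{(12)3}=\Psi_+^{1(23)}$.}

\emph{Proof.} Both sides are entire in $h$, so we may fix the total weight and take $h$ small. Put $z=(\ii u,0,-\ii v)$ with $u,v\ge1$, and
$$N=e^{\sum z_k\mu^{(k)}}\prod_{k<l}z_{kl}^{h\Omega^0_{kl}}.$$
If $\Psi$ is a solution, then $G=\Psi N^{-1}$ satisfies $\partial_vG=GC$, where $C$ is the $dv$-component of $N(\omega-N^{-1}dN)N^{-1}$.

The exponentials in $N$ have modulus one. The powers multiply an entry coming from the pair $(1,3)$ by $u^av^b(u+v)^c$. They multiply an entry coming from the pair $(2,3)$ by $v^b(u/(u+v))^a$, because it commutes with $\Omega^0_{12}+\Omega^0_{13}$. All these exponents are $O(|h|)$. Thus for some $\delta<1/2$, uniformly in $u$,
$$C=\sum_\alpha e^{\ii v\,\alpha\cdot\mu}p_\alpha+O(v^{\delta-2}),\qquad p_\alpha=O(v^{\delta-1}),\quad\partial_vp_\alpha=O(v^{\delta-2}),$$
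where $\alpha$ runs over the roots.

Integration by parts gives $Q:=\int_v^\infty C=O(v^{\delta-1})$. We have $\partial_v(G(1+Q))=GCQ$, and $CQ=O(v^{2\delta-2})$ is integrable. Hence $G(u,v)=G(u,\infty)(1+o(1))$ as $v\to\infty$, uniformly in $u$.

For $\Psi=\Psi_+^{(12)3}$, the limit $G(u,\infty)$ is $\Psi_+(z_1,z_2)$ times the inverse of its normalizing factor. This is $1+O(u^{\delta-1})$. So $G\to1$ when $u$ and $v$ both tend to infinity. Exchanging $u$ and $v$, we get the same limit for $\Psi_+^{1(23)}$. The two solutions differ by a constant left factor, which must be $1$. \qed

\section{Tensor structure}

In this section we make $W$ a tensor functor and express the braiding through the Stokes matrix.

\subsection{}\label{hlz}
We use the braided tensor structure $\boxtimes$ on $\KL_\kappa$, with unit $\V$, from \cite{KL}. For arbitrary $\g$ it is constructed in \cite{Z,H}, following \cite{HLZ}. It has the following properties.

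(a) The functor $\boxtimes$ is right exact. There is a universal logarithmic intertwining operator $\Y(m_1,z)m_2$ with coefficients in $M_1\boxtimes M_2$, and these coefficients span. Also $\Hom(M_1\boxtimes M_2,\V)=\Hom(M_1,DM_2)$, naturally.

(b) Pairing with $\Y(m_1,1)m_2$ identifies $D(M_1\boxtimes M_2)$ with the space of linear forms on $M_1\otimes M_2$ killed by some power of $\Gamma_{(1,0)}$.

(c) For real $z_1>z_2>z_{12}>0$, the associator identifies the components of each conformal weight of $\Y(m_1,z_1)\Y(m_2,z_2)m_3$ and of $\Y(\Y(m_1,z_{12})m_2,z_2)m_3$.

(d) The braiding sends $\Y(m_1,z)m_2$ to $e^{zL_{-1}}\Y(m_2,e^{\pi\ii}z)m_1$.

(e) If $\kappa\notin\Q$ and $A_1,A_2$ are $\g$-modules, then $\Ind A_1\boxtimes\Ind A_2=\Ind(A_1\otimes A_2)$, and the top component of $\Y(a_1,z)a_2$ is $z^{h\Omega}(a_1\otimes a_2)$. This identifies $\KL_\kappa$ with $\Mod(\g)_\kappa$.

\subsection{Proposition}\label{J}
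\emph{There is a natural isomorphism $J:WM_1\otimes WM_2\iso W(M_1\boxtimes M_2)$ such that}
$$[\Y(m_1,z)m_2]=J\,\Psi_+(z)(m_1\otimes m_2).$$

\emph{Proof.} By right exactness we may assume $M_k=\Ind A_k$. Put $L=M_1\boxtimes M_2$. The Jacobi identity and the $L_{-1}$-derivative property show that the left side is a formal block at $z=0$. It converges by \ref{blocks}, so it equals $J\Psi_+$ for a unique $J$. The coefficients of $\Y$ span $L$, hence $J$ is onto.

It remains to show that $\dim WL\ge\dim A_1\otimes A_2$. Let $s$ be an indeterminate. A linear form on $A_1\otimes A_2$ extends uniquely to a $\C[s]$-valued form $\sum s^j\psi_j$ on $M_1\otimes M_2$ on which $\Gamma_{(1,0)}$ acts through $s\chi$. Thus $\psi_j\gamma=\chi(\gamma)\psi_{j-1}$, with $\psi_{-1}=0$. By \ref{hlz}(b), every $\psi_j$ lies in $DL$. Since $\mathfrak m\subset\Gamma_{(1,0)}$, the series defines a $\C[s]$-linear map
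$$E:=L[s]\big/\textstyle\sum_{y\in\mathfrak m}(y-s\chi(y))L[s]\longrightarrow\C[[s]].$$
A basis of $(A_1\otimes A_2)^*$ gives maps which are independent modulo $s$. So $E$ has rank at least $\dim A_1\otimes A_2$. The module $E$ is finitely generated, and it is graded by conformal weight with $\deg s=1$. Its rank is therefore the dimension of its fiber at $s=1$, which is $WL$. \qed

\subsection{Lemma}\label{fuse}
\emph{For three modules as in \ref{three}, and for either sign,}
\begin{align*}
\Psi_\pm(z_2,z_3)\big(\Y(m_1,z_{12})m_2\otimes m_3\big)&=(J\otimes1)\,\Psi^{(12)3}_\pm(m_1\otimes m_2\otimes m_3),\\
\Psi_\pm(z_1,z_3)\big(m_1\otimes\Y(m_2,z_{23})m_3\big)&=(1\otimes J)\,\Psi^{1(23)}_\pm(m_1\otimes m_2\otimes m_3).
\end{align*}
\emph{The module which does not enter $\Y$ may be induced from a Verma module.}

\emph{Proof.} We prove the first formula; the second is symmetric. By the Jacobi identity, its left side is a formal block along $z_{12}=0$. It therefore equals $T\Psi_\pm^{(12)3}$ for a constant $T$.

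Expand in powers of $z_{12}$ and $\log z_{12}$, multiply by $N_3^{-1}$, and let $z_{23}\to\infty$ in $S_\pm$ with $z_2$ fixed. By \eqref{asy} and \ref{J}, each coefficient of the left side tends to the corresponding coefficient of $J\Psi_+(z_1,z_2)\otimes1$.

On the other hand, $N_3^{-1}Z_\pm$ is single valued in $z_{12}$ and tends to $1$ uniformly on $|z_{12}|=1$. By Cauchy's formula, each coefficient of $N_3^{-1}\Psi^{(12)3}_\pm$ tends to that of $\Psi_+(z_1,z_2)\otimes1$. Finitely many of these limits span the given weight space. Hence $N_3^{-1}TN_3\to J\otimes1$, and (U) applies. \qed

\subsection{Proposition}\label{tensor}
\emph{The pair $(W,J)$ is a tensor functor to $X$-graded vector spaces. It carries the braiding to $Pq^{\Omega^0}\Theta$.}

\emph{Proof.} Again it suffices to treat induced modules. By \ref{J} and \ref{fuse}, the classes of the two series in \ref{hlz}(c) are expansions of the solutions
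$$J(1\otimes J)\Psi_+^{1(23)}\quad\text{and}\quad J(J\otimes1)\Psi_+^{(12)3}$$
at $z_3=0$. These are convergent double expansions at normal crossings of regular singularities. In both, the components of given conformal weight are the terms of the expansion under $z\mapsto sz$, $s\to0$. So the associator carries one solution to the other. By Lemma \ref{same} it carries $J(1\otimes J)$ to $J(J\otimes1)$. Clearly $W\V=\C$.

Let $b$ be the braiding transported by $J$. By \ref{hlz}(d),
$$b\,\Psi_+(z)=e^{z(\mu^{(1)}+\mu^{(2)})}\Psi_+(e^{\pi\ii}z)P.$$
In $S_-$ the right side is $Pq^{\Omega^0}N(1+o(1))$. By (U) it equals $Pq^{\Omega^0}\Psi_-(z)$, as required. \qed

\section{Stokes matrices and the quantum group}

Here we lift $W$ to a braided tensor functor with values in $\Rep_q$, and compute it on Weyl modules. We write $h_0=1/\kappa$ for the given level and let $h$ vary.

\subsection{Formal parameter}\label{formal}
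For $\g$-modules, let $\Psi_0=z^{h\Omega}(1+O(z))$ be the solution of the two point system normalized at $0$. Then $J=\Psi_0\Psi_+^{-1}$ is meromorphic in $h$. By \ref{hlz}(e), it agrees with the $J$ of \ref{J} for $h\notin\Q$. Its Taylor series at $h=0$ is the twist $J\in U(\g)^{\otimes2}[[h]]$ of Toledano Laredo. (His solutions are our $\Psi^{-1}$, with parameters $-h,-\mu$.) We use two results from \cite{TL} and \cite[\S\S1.2, 1.3, 3]{TX}.

(a) The algebra $U(\g)[[h]]$, with the coproduct twisted by $J$ and the $R$-matrix $J_{21}^{-1}q^\Omega J=q^{\Omega^0}\Theta$, is isomorphic as a quasitriangular Hopf algebra to the Drinfeld--Jimbo quantum group. The isomorphism is the identity on the Cartan subalgebra.

(b) Let $\mathcal K_\alpha$ be the Casimir element of the $\mathfrak{sl}_2$-subalgebra of a root $\alpha$. As a function of $\mu$ in the dominant chamber, $J$ satisfies
$$dJ=-\frac h2\sum_{\alpha>0}\big(\Delta(\mathcal K_\alpha)J-J(\mathcal K_\alpha^{(1)}+\mathcal K_\alpha^{(2)})\big)\,d\log(\alpha\cdot\mu).$$

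By (a) we have elements $E_i,F_i\in U(\g)[[h]]$, and the Taylor series of $\Theta$ is the series $\sum\Theta_\nu$ of \ref{not}. Let $w_i$ be a highest vector of the fundamental module $V_{\omega_i}$. Rescaling $E_i$ and $F_i$ inversely to each other, we arrange that $F_iw_i=f_iw_i$. Then $E_if_iw_i=w_i$.

\subsection{}\label{eps}
Choose a complex weight $\Lambda$ such that
\begin{equation}\label{gen}
h_0\,\Lambda\cdot\beta\notin\Q+\Q h_0\qquad(0\ne\beta\in Y).
\end{equation}
Let $C^+$ be the Verma module with highest weight $\Lambda$, and $C^-$ the one with lowest weight $-\Lambda$. Denote their generators by $m^\pm$. For $k\ge1$ define entire functions of $h$:

$\varepsilon^+_{i,k}$ is the coefficient of $f_i^{k-1}m^+\otimes f_iw_i$ in $\Theta(f_i^km^+\otimes w_i)$;

$\varepsilon^-_{i,k}$ is the coefficient of $w_i\otimes e_i^{k-1}m^-$ in $\Theta(f_iw_i\otimes e_i^km^-)$.

\noindent By \eqref{rank1}, as formal series,
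\begin{equation}\label{EF}
\begin{aligned}
(q_i-q_i^{-1})E_i\,f_i^km^+&=\varepsilon^+_{i,k}\,f_i^{k-1}m^+,\\
(q_i-q_i^{-1})F_i\,e_i^km^-&=\varepsilon^-_{i,k}\,e_i^{k-1}m^-.
\end{aligned}
\end{equation}

\subsection{Lemma}\label{nonzero}
\emph{One has $\varepsilon^\pm_{i,k}(h_0)\ne0$.}

\emph{Proof.} Put $\tau=d_ih$, $l=\langle\alpha_i^\vee,\Lambda\rangle$ and $s=\alpha_i\cdot\mu$.

(i) The two vectors in the definition of $\varepsilon^+_{i,k}$ span a weight space. Up to scalar terms, the system on it is
\begin{equation}\label{kummer}
\psi'=\psi\left(\begin{pmatrix}s&0\\0&0\end{pmatrix}+\frac Bz\right),\qquad B=\tau\begin{pmatrix}k-1-l&k(l-k+1)\\1&-k\end{pmatrix}.
\end{equation}
Put $x=\tau(l-k+1)$ and $y=-\tau k$. Solving by power series, we find that the $(1,2)$ entries of $\Psi_\pm$ are the Borel sums of
$$kx\,s^{-1}z^{B_{11}-1}e^{sz}\,{}_2F_0\big(1+x,1+y;1/(sz)\big).$$
The jump of ${}_2F_0(a,b;1/\zeta)$ across the positive axis is
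$$\pm\frac{2\pi\ii\,e^{-\zeta}\zeta^{a+b-1}}{\Gamma(a)\Gamma(b)}\,(1+o(1)).$$
Since $x+y=B_{22}-B_{11}$, this gives
\begin{equation}\label{gamma}
\varepsilon^+_{i,k}=\pm\frac{2\pi\ii\,kx\,s^{x+y}}{\Gamma(1+x)\Gamma(1+y)}.
\end{equation}
At $h_0$ we have $x\notin\Z$ by \eqref{gen}. Also $y\notin\Z_{<0}$, because $h_0\notin\Q_{>0}$. So \eqref{gamma} is nonzero.

(ii) The two vectors in the definition of $\varepsilon^-_{i,k}$ span the two top eigenspaces of $\mu^{(1)}$ in their weight space. The corresponding $2\times2$ block of the system is again \eqref{kummer}, but now there are further components. We remove them by moving $\mu$.

By \ref{formal}(b), $d_\mu\Theta$ is the commutator of $\Theta$ with a multiple of $h\sum(\mathcal K_\alpha^{(1)}+\mathcal K_\alpha^{(2)})\,d\log(\alpha\cdot\mu)$. Each of $w_i$, $f_iw_i$, $e_i^jm^-$ spans a weight space, so the $\mathcal K_\alpha$ act on it by scalars. Hence
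$$\varepsilon^-_{i,k}=\varepsilon(h)\prod_\alpha(\alpha\cdot\mu)^{hn_\alpha}$$
with constants $n_\alpha$. This holds for Taylor series, and so for all $h$. It therefore suffices to prove nonvanishing for one admissible $\mu$.

Let $s\to0$ through admissible values, keeping the other $\alpha_j\cdot\mu$ fixed. The columns of $\Psi_\pm^{-1}$ solve $\xi'=-(T_0+\tilde B/z)\xi$. Split $\xi=(\xi_t,\xi_r)$ into the two top components and the rest. The block $T_t$ of $T_0$ has eigenvalues $s,0$, and those of $T_r$ are at most $-\delta<0$, with $\delta$ independent of $s$. The condition $\xi_r=Q\xi_t$ is preserved by the system if
$$Q'=QT_t-T_rQ-z^{-1}(\tilde B_{rt}+\tilde B_{rr}Q-Q\tilde B_{tt}-Q\tilde B_{tr}Q).$$
The operator $Q\mapsto QT_t-T_rQ$ has eigenvalues at least $\delta$. Integrating along the rays $z+\mathbb R_{\ge0}$ and applying the contraction principle gives a solution $Q=O(z^{-1})$ for large $z$ in $|\arg z|\le3\pi/4$, uniformly in $s$.

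The solutions with $\xi_r=Q\xi_t$ form a plane and have at most polynomial growth on the positive axis. So this plane is spanned by the first two columns of either $\Psi_\pm^{-1}$. Consequently $\varepsilon^-_{i,k}$ is the Stokes multiplier of the system for $\xi_t$. In the variable $\zeta=sz$ this system is
$$d\xi_t/d\zeta=-\big(\operatorname{diag}(1,0)+B/\zeta+O(s\zeta^{-2})\big)\xi_t,\qquad|\zeta|\ge1,\ |\arg\zeta|\le3\pi/4.$$
The perturbation is integrable and tends to zero. The integral equations for the canonical solutions, taken along rays parallel to the sides of $S_\pm$, show that these solutions converge to the unperturbed ones. Hence $s^{-x-y}\varepsilon^-_{i,k}$ tends to the value of \eqref{gamma} at $s=1$, which is nonzero. \qed

\subsection{}\label{ops}
For $M\in\KL_\kappa$ and $a\in WM$, define $F_i^{(n)}a$ and $E_i^{(n)}a$ by
\begin{align*}
\Theta(f_i^nm^+\otimes a)&=q_i^{n(n-1)/2}\,\varepsilon^+_{i,1}\cdots\varepsilon^+_{i,n}\ m^+\otimes F_i^{(n)}a+\cdots,\\
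\Theta(a\otimes e_i^nm^-)&=q_i^{n(n-1)/2}\,\varepsilon^-_{i,1}\cdots\varepsilon^-_{i,n}\ E_i^{(n)}a\otimes m^-+\cdots.
\end{align*}
The dots stand for terms in the other weight spaces of $C^\pm$. These operators are well defined by Lemma \ref{nonzero}, and natural in $M$ by \ref{two}.

\subsection{Proposition}\label{lift}
\emph{These operators make $(W,J)$ a braided tensor functor $\KL_\kappa\to\Rep_q$.}

\emph{Proof.} It is enough to consider induced modules. On a fixed nil-module $A$, the operators of \ref{ops} are meromorphic in $h$ and holomorphic at $h_0$.

Suppose first that $A$ is a $\g$-module. By \eqref{rank1} and \eqref{EF}, their expansions at $h=0$ are the divided powers of \ref{formal}. So, identically in $h$, they satisfy the quantum group relations, $\Theta$ equals $\sum\Theta_\nu$, and $J$ intertwines the coproduct.

For $h\notin\Q$ near $h_0$, every object is induced from a $\g$-module. By naturality the same three assertions then hold for all nil-modules at such $h$. The first two are identities between meromorphic functions, so they hold for germs at $h_0$. Thus the germs of holomorphic $A$-valued functions form a lattice, stable under divided powers, in a module over the generic quantum group. Specializing at $h_0$ makes $A$ an object of $\Rep_q$. The $\Theta_\nu$ lie in Lusztig's integral form, so $Pq^{\Omega^0}\Theta$ specializes to the braiding of $\Rep_q$.

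It remains to show that $J$ is a homomorphism at $h_0$. On $C^+\otimes A_1\otimes A_2$ put
$$\tilde\Theta=\Psi_-^{1(23)}\big(\Psi_+^{1(23)}\big)^{-1}.$$
It is entire in $h$. At every level outside $\Q_{\ge0}$, Lemma \ref{fuse} gives
\begin{equation}\label{int}
\Theta_{C^+,\,\Ind A_1\boxtimes\Ind A_2}\,(1\otimes J)=(1\otimes J)\,\tilde\Theta .
\end{equation}
Apply the first formula of \ref{ops} to $\tilde\Theta$ in place of $\Theta$. This gives an operator on $A_1\otimes A_2$ which is holomorphic at $h_0$. For $h\notin\Q$ near $h_0$ it is the coproduct of $F_i^{(n)}$, by \eqref{int}. By continuity this remains true at $h_0$. Then \eqref{int} at $h_0$ says that $J$ intertwines $F_i^{(n)}$.

For $E_i^{(n)}$ use $A_1\otimes A_2\otimes C^-$ and $\Psi_\pm^{(12)3}$. Proposition \ref{tensor} completes the proof. \qed

\subsection{Lemma}\label{integral}
\emph{Let $u\in C^+$ have weight $\Lambda-\eta$. For a finite dimensional $\g$-module $V$ and $a\in V$, let $m^+\otimes X_ua$ be the $m^+$-component of $\Theta(u\otimes a)$. At $h_0$, the operator $X_u$ is the action of an element of Lusztig's $U^-_{-\eta}$.}

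\emph{Proof.} Let $\{b\}$ be a PBW basis of divided power monomials in the integral form of $U^-_{-\eta}$. By \ref{formal}(a), $X_u=\sum c_b\,b$, with formal series $c_b$ which do not depend on $V$.

By the formula of De Concini and Kac \cite[1.9]{DK}, the determinant of the contravariant form for the highest weight $\lambda$ is, in this basis and up to a unit,
$$\prod_{\beta>0}\prod_{m\ge1}\left(\frac{[\langle\beta^\vee,\lambda+\rho\rangle-m]_{q_\beta}}{[m]_{q_\beta}}\right)^{p(\eta-m\beta)}.$$
Here $p$ is Kostant's partition function and $q_\beta=q^{\beta\cdot\beta/2}$.

Take $\lambda+\rho=n\rho$ with $n$ large. If $h_0\in\Q$, require also that $q^{2n}=1$ at $h_0$. In that case each ratio specializes to $\pm1$ or to $\pm(n\langle\beta^\vee,\rho\rangle-m)/m$. In all cases the determinant is nonzero at $h_0$.

Let $v_\lambda$ be the highest vector of $V_\lambda$. The vectors $bv_\lambda$ are then holomorphic and linearly independent at $h_0$. The vector $X_uv_\lambda$ is entire in $h$. By Cramer's rule, the $c_b$ are expansions of meromorphic functions which are regular at $h_0$. \qed

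\subsection{Theorem}\label{weyl}
\emph{For $\lambda\in X^+$ one has $W(\Ind V_\lambda)\simeq\Delta(\lambda)$.}

\emph{Proof.} We work at $h=h_0$. The highest vector gives a homomorphism $\Delta(\lambda)\to W(\Ind V_\lambda)=V_\lambda$ between spaces of equal dimension. Suppose it is not onto. Then, for some $\nu\ne\lambda$, there is a nonzero form $\xi$ on the $\nu$-weight space of $V_\lambda$ which vanishes on the images of all $F_i^{(n)}$, $n>0$.

Consider the form $\tilde\xi=(m^+)^*\otimes\xi$ on the weight space $(C^+\otimes V_\lambda)_{\Lambda+\nu}$. Lemma \ref{integral} gives $\tilde\xi\Theta=\tilde\xi$. The Stokes matrix across the negative axis also fixes $\tilde\xi$, since it can only lower the first factor. Therefore
$$p(z)=z^{-h\Lambda\cdot\nu}e^{-z\,\mu\cdot\Lambda}\,\tilde\xi\,\Psi_+(z)$$
is single valued on $\C^*$ and tends to $\tilde\xi$ at infinity in every direction. It has moderate growth at $0$, so it is a polynomial in $z^{-1}$, of some degree $r\ge0$.

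The leading term of the equation at $z=0$ shows that $h\Lambda\cdot\nu-r$ is an eigenvalue of $h\Omega$. The module $C^+\otimes V_\lambda$ is filtered by Verma modules of highest weights $\Lambda+\beta$, where $\beta$ is a weight of $V_\lambda$. So the eigenvalues of $\Omega$ are the numbers $\Lambda\cdot\beta+c(\beta)-c(\lambda)$. Condition \eqref{gen} forces $\beta=\nu$, and we obtain
$$r=h\,\big(c(\lambda)-c(\nu)\big).$$
But $c(\lambda)-c(\nu)$ is a positive rational number, and $h\notin\Q_{\ge0}$. This is a contradiction. \qed

\section{Equivalence theorems}

We now prove the equivalences (c) and (b) of the Introduction.

\subsection{Equivalence theorem}\label{main}
\emph{Let $\g$ be any simple Lie algebra and let $\kappa\notin\Q_{\ge0}$. Then $W:\KL_\kappa\to\Rep_q$ is an equivalence of braided tensor categories, and it sends Weyl modules to Weyl modules.}

\emph{Proof.} (i) \emph{The map $\Hom(M,\V)\to\Hom(WM,\C)$ is bijective for all $M$.} Since $\V=D\V$, we have $\Hom(\Ind A,\V)=(A^*)^\g$, which is exact in $A$. For $A=V_\lambda$ the assertion follows from Theorem \ref{weyl}: both sides are $\C$ if $\lambda=0$, and zero otherwise. Every nil-module is an iterated extension of modules $V_\lambda$, so the five lemma gives the assertion for all induced modules. Both sides are left exact in $M$, and the general case follows from a presentation.

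(ii) \emph{Every object of $\Rep_q$ is a quotient of some $WM$.} By \cite[31.2.7]{Lu}, it is a quotient of a finite sum of modules $\Delta(\lambda)\otimes\Delta(\lambda')$. By \ref{lift} and \ref{weyl}, such a module is $W(\Ind V_\lambda\boxtimes\Ind V_{\lambda'})$.

(iii) By \ref{hlz}(a), step (i) and Proposition \ref{lift}, there are bijections, natural in $M$,
\begin{align*}
\Hom(M,DL)&=\Hom(M\boxtimes L,\V)\\
&=\Hom(WM\otimes WL,\C)=\Hom(WM,(WL)^*).
\end{align*}
By naturality the composite is $f\mapsto\theta_L\circ Wf$, for a morphism $\theta_L:W(DL)\to(WL)^*$.

By (ii) there is a surjection $WM\to(WL)^*$. It factors through $\theta_L$, so $\theta_L$ is onto and $\dim W(DL)\ge\dim WL$. Replacing $L$ by $DL$ gives the opposite inequality. Hence $\theta_L$ is an isomorphism, and $W$ is fully faithful.

Finally, by (ii), every object of $\Rep_q$ is the cokernel of a map $WM_1\to WM_0$. Since $W$ is full and right exact, this cokernel lies in its essential image. \qed

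\subsection{The algebra $\A_\kappa$}\label{alg}
For $\kappa\in\Q$, let $\ell_i$ be the order of $q_i^2$. We impose the hypothesis of \cite[2.2]{FS}:
\begin{equation}\label{ell}
\ell_i>1\ \text{ for all }i,\qquad\ell_i>1-\langle\alpha_i^\vee,\alpha_j\rangle\ \text{ for }i\ne j.
\end{equation}
It holds, for instance, when all $\ell_i\ge5$. Put $Y^*=\bigoplus\Z\ell_i\alpha_i$. For $\kappa\notin\Q$, put $Y^*=0$.

Let $\mathcal C_q$ be the category of finite dimensional $X$-graded modules over the small quantum group, and let $\Res:\Rep_q\to\mathcal C_q$ be the restriction. We need three known results for rational $\kappa$.

(a) There are braided tensor equivalences $\FM_\kappa\simeq\mathcal{FS}_q\simeq\mathcal C_q$. The first is the Riemann--Hilbert correspondence. Neither it nor the definition of $\FM_\kappa$ in \cite{KS} uses the irrationality of $\kappa$. The second is the main theorem of \cite{BFS,FS}. We normalize the connections so that the braiding on highest weight components is $q^{\lambda\cdot\lambda'}$.

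(b) In any object of $\Rep_q$, the vectors with weights in $Y^*$ which are killed by all $E_i,F_i$ form a submodule. The modules with weights in $Y^*$ form a semisimple category, with simple objects indexed by $X^+\cap Y^*$. They have trivial double braiding with every object. This is the quantum Frobenius theory \cite[Ch.~35]{Lu}, \cite{N2}.

(c) The Steinberg module $\mathrm{St}\in\Rep_q$ restricts to a projective object of $\mathcal C_q$ \cite{N1}.

For $\kappa\notin\Q_{\ge0}$, let $\mathbb L(\lambda)$ be the simple quotient of $\Ind V_\lambda$, and define
$$\A_\kappa=\bigoplus_{\lambda\in X^+\cap Y^*}\mathbb L(\lambda)\otimes\big(W\mathbb L(\lambda)\big)_0^* .$$
The subscript denotes the zero weight space. On sums of these $\mathbb L(\lambda)$, the ind-object $\A_\kappa$ represents the functor $M\mapsto(WM)_0^*$. The product of linear forms, transported by $J$, makes it a commutative algebra. In Frobenius terms it is the algebra of functions on $\check G/\check T$, cf.\ \cite{AG}.

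Let $\Mod(\A_\kappa)$ be the category of $\A_\kappa$-modules which are quotients of some $\A_\kappa\boxtimes M$ with $M\in\KL_\kappa$. By (b), the tensor product over $\A_\kappa$ makes it a braided tensor category.

\subsection{Theorem}\label{fm}
\emph{Let $\kappa\in\C^*$, and assume \eqref{ell} if $\kappa\in\Q$. If $\kappa\notin\Q_{>0}$, there is a braided tensor equivalence}
$$\Phi_\kappa:\FM_\kappa\iso\Mod(\A_\kappa).$$
\emph{If $\kappa\in\Q_{>0}$, then $\FM_\kappa\simeq\Mod(\A_{\kappa'})$ for any $\kappa'<0$ with $1/\kappa'-1/\kappa\in4|X/Y|\,\Z$.}

\emph{Proof.} For $\kappa\notin\Q$ we have $\A_\kappa=\V$, and the statement is the theorem of \cite{KS}. The levels $\kappa$ and $\kappa'$ give the same root $q^{1/(2|X/Y|)}$, and hence the same braided category $\mathcal C_q$. By \ref{alg}(a) it remains to treat $\kappa\in\Q_{<0}$.

Pass to ind-completions, and let $I$ be the right adjoint of the braided tensor functor $\Res$. It commutes with filtered colimits. By rigidity, $I(M)\otimes V=I(M\otimes\Res V)$.

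The space $\Hom(V,I(\C))$ consists of the weight zero forms on $V$ killed by all $E_i,F_i$. By \ref{alg}(b), these are the weight zero forms on the largest quotient of $V$ with weights in $Y^*$. So Theorem \ref{main} identifies the algebra $I(\C)$ with $W(\A_\kappa)$.

A short exact sequence in $\mathcal C_q$ splits after tensoring with $\Res\mathrm{St}$, by \ref{alg}(c). Its image under $I$ therefore becomes exact after tensoring with $\mathrm{St}$. Hence $I$ is exact.

For $\gamma\in X$, the object of $\mathcal C_q$ representing the $\gamma$-weight space is finite dimensional and projective, hence also injective. It embeds in $\Res(\Delta(\lambda)\otimes\Delta(\lambda'))$ for suitable large $\lambda,\lambda'$ \cite[25.2.1]{Lu}, so it is a direct summand. Thus every object of $\mathcal C_q$ is a quotient of some $\Res V$, and $I$ is faithful.

By the Barr--Beck theorem, $I$ identifies the ind-completion of $\mathcal C_q$ with the category of $I(\C)$-modules. It sends $\Res V$ to the free module $I(\C)\otimes V$, and so sends $\mathcal C_q$ onto the finitely generated modules. The inverse functor is $M\mapsto\Res(M)\otimes_{\Res I(\C)}\C$, which is a braided tensor functor. Combining this with Theorem \ref{main} and \ref{alg}(a) gives $\Phi_\kappa$. \qed

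\subsection{Remark}
Theorem \ref{main} implies that $W$ is exact and that $\KL_\kappa$ is rigid. The second statement recovers the rigidity theorem of \cite{M} at these levels. The condition $\kappa\notin\Q_{>0}$ enters the analysis at two places: the factor $\Gamma(1+y)$ in \eqref{gamma}, and the last step in the proof of Theorem \ref{weyl}.

\end{document}
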